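# The Ax–Kochen isomorphism theorem for arbitrary ultrafilters

Claude

*Autonomous unpublished manuscript*

**Abstract.** In §1 we show that the Ax–Kochen isomorphism can fail for every nonprincipal ultrafilter at once. In our model $2^{\aleph_0}=\aleph_2$, and every isomorphism between ultraproducts of discrete valuation rings with countable residue fields is a product isomorphism, even when the two ultrafilters differ. All ultrapowers of $\mathbb R$ over $\omega$ are rigid and Scott complete there. In §2 we show that in the Miller model the Ax–Kochen isomorphism exists for every ultrafilter. The isomorphism theorem is therefore not equivalent to the continuum hypothesis.

## Introduction

All ultrafilters below are nonprincipal and live on a countable set. For an ultrafilter $U$ on the primes, consider the statement
$$\prod_p\mathbb Q_p/U\;\cong\;\prod_p\mathbb F_p((t))/U.\tag{AK}$$
Ax and Kochen [AK] proved it for all $U$ from the continuum hypothesis (CH). Shelah [Sh405] added $\aleph_3$ Cohen reals to a prepared ground model and obtained one specially constructed ultrafilter for which it fails. For that ultrafilter, every isomorphism between ultraproducts of discrete valuation rings with countable residue fields is an ultraproduct of isomorphisms.

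Two questions remain. Can (AK) fail for every $U$? Must it fail for some $U$ when CH is false? We answer the first positively and the second negatively.

Call an isomorphism $F:\prod_nK_n/U\to\prod_mL_m/W$ a *product isomorphism* if there are a map $\sigma$, injective on a set in $W$ and carrying $W$ to $U$, and isomorphisms $f_m:K_{\sigma(m)}\to L_m$ for $W$-most $m$, such that
$$F(c/U)=\big(f_m(c(\sigma m))\big)_m/W.$$
A *valued field* is a field with a nontrivial absolute value, possibly archimedean. *Separable* is meant topologically. The topology on an ultraproduct is described in 1.2.

**Proposition A.** *It is consistent with ZFC that $2^{\aleph_0}=\aleph_2$ and the following hold for all ultrafilters $U$ and $W$.*

1. *If $R_n,S_m$ are discrete valuation rings with countable residue fields, every isomorphism $\prod R_n/U\to\prod S_m/W$ is a product isomorphism.*
2. *If $K_n,L_m$ are separable valued fields, every isomorphism of topological fields $\prod K_n/U\to\prod L_m/W$ is a product isomorphism, with each $f_m$ a homeomorphism.*
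3. *The fields $\prod\mathbb Q_p/U$ and $\prod\mathbb F_p((t))/W$ are not isomorphic.*

The value $\aleph_2$ is the least possible. The countability assumption in (1) cannot be dropped (1.15).

**Proposition C.** *In the Miller model, where $2^{\aleph_0}=\aleph_2$, (AK) holds for every ultrafilter $U$.*

In [Sh509], Shelah extended his method to structures with the strong independence property, again for one ultrafilter and with $\aleph_3$ Cohen reals. Countable elementarily equivalent structures with no isomorphic ultrapowers over $\omega$ appear in [Sh326] and [Go], but these structures are designed for the purpose. Golshani and Shelah [GS1] proved that Keisler's isomorphism theorem for structures of size continuum implies CH. In [GS2] they obtained isomorphisms for all ultrafilters without CH, for structures of size at most $\aleph_1$. Since $\mathbb Q_p$ has size continuum, that result does not give Proposition C.

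Several ideas here come from earlier work. Reflecting an isomorphism to an intermediate model and testing it on a generic branch is the plan of [Sh405]. Finding a definable lifting and then proving it trivial is the usual plan for quotients modulo finite sets; see [DFV] for reduced products of fields. Silver reals and interval partitions are used against all ultrafilters at once in [CG]. Our counting of possibilities in an iteration goes back to Laver [La]. The completeness assertion in 1.3 is related to preservation results for coherent families, such as those in [Ban, §7].

We do not extend Shelah's auxiliary theorem on trees to all ultrafilters, and we do not treat larger values of the continuum.

## 1. Obstructing the isomorphism for every ultrafilter

### 1.1 Discussion

The forcing is chosen without reference to any ultrafilter. It gives a lifting of a given isomorphism on a small compact set, with finitely many continuous alternatives at each coordinate. A category argument turns these alternatives into one additive function. Multiplication then recovers the whole isomorphism from that function.

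### 1.2 Definition

Let $\mathcal E$ be the set of sequences of positive rationals. Given metric spaces $L_m$, write $d(y,z)\le_W\varepsilon$ if $d(y(m),z(m))\le\varepsilon(m)$ for $W$-most $m$. These relations, for $\varepsilon\in\mathcal E$, define a Hausdorff uniform structure on $\prod L_m/W$. An ultraproduct of finite subsets of the $L_m$ is uniformly discrete. We identify elements of ultraproducts with representatives.

Fix $\nu:\omega\to\omega$ with all fibres infinite, and call its fibres *columns*. A set is *thin* if it meets each column in a finite set. Let
$$X=\prod_{i<\omega}\{0,\dots,i+1\}.$$
A *box* is a nonempty set $q=\prod q_i\subseteq X$ such that, for all $n$ and $k$, some $i$ in column $n$ has $\{0,\dots,k\}\subseteq q_i$. There are then infinitely many such $i$.

### 1.3 The main result for boxes

**Proposition B.** *It is consistent with ZFC that $2^{\aleph_0}=\aleph_2$ and the following hold for every ultrafilter $W$ and all complete separable metric spaces $L_m$.*

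1. *The space $L=\prod L_m/W$ is complete.*
2. *Suppose that $H:X\to L$ satisfies*

   $(*)$ *for each $\varepsilon\in\mathcal E$ there is a thin $T$ such that $a{\restriction}T=a'{\restriction}T$ implies $d(H(a),H(a'))\le_W\varepsilon$.*

   *Then there are a box $q$ and finite sets $\mathcal F_m$ of continuous functions $q\to L_m$ such that, for each $a\in q$,*
   $$H(a)(m)\in\{\Phi(a):\Phi\in\mathcal F_m\}\quad\text{for $W$-most }m.$$

We derive Proposition A from this in 1.4–1.8, and prove it in 1.9–1.13.

### 1.4 Lemma

*Let $C$ be a countable product of nonempty finite sets.*

(a) *Suppose given countably many continuous maps from $C$ to metric spaces, each with a countable set of marked values. For comeager many $w$, each map taking a marked value at $w$ is constant near $w$.*

(b) *If $G\subseteq C$ is comeager and $B_0,B_1,\dots$ are infinite sets of coordinates, there are $z\in C$ and $i_0<i_1<\cdots$, with $i_j\in B_j$, such that every point agreeing with $z$ off $\{i_j:j<\omega\}$ is in $G$.*

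(c) *A coordinatewise surjection between such products pulls comeager sets back to comeager sets.*

*Proof.* For (a), avoid the boundaries of the fibres of the marked values. For (c), the map is continuous and open.

For (b), let $G\supseteq\bigcap G_j$ with each $G_j$ dense and open. Suppose $i_0,\dots,i_{j-1}$ and an initial segment of $z$ containing them have been chosen. There are finitely many assignments to these $j$ coordinates. Extend $z$ once for each assignment, so as to guarantee membership in $G_j$. Then choose $i_j\in B_j$ beyond the segment obtained. ∎

### 1.5 An additive lifting

Assume the conclusions of Proposition B. Let $K_n,L_m$ be complete separable valued fields, and let
$$F:\prod K_n/U\to\prod L_m/W$$
be a continuous field embedding. In 1.5–1.7, "most" refers to $W$.

Enumerate a countable dense subfield $D_n\subseteq K_n$, starting with $0,1$. Read the digit $k$ at coordinate $i$ as the $k$-th element of $D_{\nu(i)}$. Thus $X=\prod A_i$, where $A_i\subseteq D_{\nu(i)}$ is finite and contains $0,1$. Each element of $D_n$ belongs to $A_i$ for all large $i$ in column $n$.

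Choose nonzero $e_i\in K_{\nu(i)}$ with $|\lambda e_i|\le2^{-i}$ for all $\lambda\in A_i$, and put
$$H(a)=F\Big(\Big(\sum_{\nu(i)=n}a_ie_i\Big)_n\Big).$$
Continuity of $F$ gives $(*)$, so we obtain $q$ and the sets $\mathcal F_m$.

We may assume $q=X$. To see this, choose $i_0<i_1<\cdots$ with $\nu(i_j)=\nu(j)$ and $A_j\subseteq q_{i_j}$, and freeze all other coordinates. Replace $e_j$ by $e_{i_j}$, and subtract the image of the frozen part from $H$ and from the members of $\mathcal F_m$.

Call a continuous $\phi:X\to L_m$ *additive* if $\phi(a)=\sum_i\phi_i(a_i)$ for functions $\phi_i$ with $\phi_i(0)=0$. Let $[a,a']_J$ be the point that agrees with $a'$ on $J$ and with $a$ elsewhere. Additive functions, and also $H$, satisfy
$$\phi(a)+\phi(a')=\phi([a,a']_J)+\phi([a',a]_J).\tag1$$
Conversely, a continuous solution of (1) is additive up to a constant: take $a'=0$, remove the coordinates of $a$ one at a time, and pass to the limit.

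**Claim.** *There are additive $\phi_m:X\to L_m$ and countable subgroups $E_m\subseteq L_m$ such that, for every $w\in X$,*
$$H(w)(m)-\phi_m(w)\in E_m\quad\text{for most }m.\tag2$$

*Proof.* Consider all equations
$$\Phi(a)+\Phi'(a')=\Psi([a,a']_J)+\Psi'([a',a]_J),\tag3$$
where the four functions come from one $\mathcal F_m$. Call $(a,a',J)$ *good* if each such equation that holds at this triple holds on a neighbourhood of it. The good triples are comeager by 1.4(a). By the Kuratowski–Ulam theorem, we can fix $a$ such that
$$G=\{a':(a,a',J)\text{ is good for some }J\}$$
is comeager.

Choose $\Phi_m\in\mathcal F_m$ with $H(a)(m)=\Phi_m(a)$ for most $m$. If there is an additive function that differs from $\Phi_m$ by a constant near $a$, let $\phi_m$ be one. Otherwise let $\phi_m=0$. Let $E_m$ be generated by the values that some $\Phi-\phi_m$, with $\Phi\in\mathcal F_m$, takes identically on a nonempty open set. This group is countable.

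Let $a'\in G$, with witness $J$. Since $H$ satisfies (1), for most $m$ some equation (3) holds at $(a,a',J)$ with $\Phi=\Phi_m$ and $\Phi'(a')=H(a')(m)$. Fix such an $m$. For all large $N$, the equation survives every change of the triple at coordinates $\ge N$.

Keep the first $N$ coordinates fixed, and regard the four terms as functions $\alpha,\alpha',\beta,\beta'$ of the remaining coordinates. If $(u,u')$ is obtained from $(t,t')$ by exchanging some coordinates, then
$$\alpha(t)+\alpha'(t')=\beta(u)+\beta'(u')=\alpha(u)+\alpha'(u').$$
The second equality uses the empty exchange. Exchanging all coordinates shows that $\alpha-\alpha'$ is constant. Consequently $\alpha$ satisfies (1), and $\phi_m$ was chosen by the first alternative.

For large $N$, both $\alpha$ and $\alpha'$ therefore differ from $\sum_{i\ge N}\phi_{m,i}$ by constants. So $\Phi'-\phi_m$ is constant near $a'$, which proves (2) for $w=a'$.

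Now let $w$ be arbitrary. By 1.4(c) there are $a'$ and $J$ such that $a'$, $[w,a']_J$ and $[a',w]_J$ all lie in $G$. Apply (1) to $H$ and to $\phi_m$. ∎

### 1.6 Lemma

*For most $m$, the set $N_m=\{i:\phi_{m,i}(1)\ne0\}$ is not thin.*

*Proof.* Suppose $N_m$ is thin for all $m\in Y$, where $Y\in W$. From each column $n$ remove the sets $N_m$ with $m\in Y$ and $m\le n$. The remaining set $J$ is infinite in every column and meets each $N_m$, for $m\in Y$, in a finite set.

Let $C$ be the set of $0$–$1$ points supported in $J$. For $m\in Y$ the set $\phi_m[C]$ is finite, so $E'_m=E_m+\phi_m[C]$ is countable. By (2), each $w\in C$ has $H(w)(m)\in E'_m$ for most $m$.

For $m\in Y$ and $\Phi\in\mathcal F_m$, let $O_\Phi$ be the open subset of $C$ on which $\Phi{\restriction}C$ is locally constant. By 1.4(a,b) we can freeze coordinates, leaving infinitely many free in each column, to obtain $C'\subseteq C$ such that for all these $\Phi$:

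- $C'$ misses the boundary of $O_\Phi$;
- if $w\in C'$ and $\Phi(w)\in E'_m$, then $w\in O_\Phi$.

Each $C'\cap O_\Phi$ is compact, so $\Phi$ takes finitely many values on it. Hence $H[C']$ lies in an ultraproduct of finite sets and is uniformly discrete.

For any thin $T$, however, there are two points of $C'$ that agree on $T$ and differ at exactly one place in each column. Their images under $H$ are distinct, because the $e_i$ are nonzero and $F$ is injective. This contradicts $(*)$. ∎

### 1.7 Recovering the embedding

**Lemma.** *There are $\sigma:\omega\to\omega$ and maps $f_m:D_{\sigma(m)}\to L_m$, preserving $0$ and $1$, such that for every $c\in\prod D_n$,*
$$F(c)(m)=f_m(c(\sigma m))\quad\text{for most }m.$$

*Proof.* By 1.6 we need only consider $m$ for which $N_m$ is not thin. Let $\sigma(m)$ be the index of a column that meets $N_m$ in an infinite set. Define $f_m(\lambda)$ to be the eventual value of
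$$\phi_{m,i}(\lambda)/\phi_{m,i}(1)\qquad(i\in N_m,\ \nu(i)=\sigma(m))$$
if there is one, and $0$ otherwise.

Given $c$, let $J=\{i:c(\nu i)\in A_i\}$, a set with thin complement. Let $C$ be the set of $0$–$1$ points supported in $J$. For $w\in C$, define $cw\in X$ by $(cw)_i=c(\nu i)w_i$. Then $H(cw)=F(c)H(w)$. Put
$$\psi_m(w)=\phi_m(cw)-F(c)(m)\,\phi_m(w).$$
By (2), for each $w\in C$ and most $m$, the value $\psi_m(w)$ lies in the countable set $E_m+F(c)(m)E_m$.

By 1.4(a) there is $w\in C$ such that $\psi_m$ is constant near $w$ for most $m$. For such $m$, changing one coordinate of $w$ gives
$$\phi_{m,i}(c(\nu i))=F(c)(m)\,\phi_{m,i}(1)$$
for all large $i\in J$. The definition of $f_m$ now gives the result. ∎

### 1.8 Proposition B implies Proposition A

We first prove (2). Let $\hat K_n,\hat L_m$ be the completions. The original ultraproducts are dense in the ultraproducts of the completions, which are complete by B(1). So $F$ and $F^{-1}$ extend to continuous embeddings between these.

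Apply 1.7 in both directions, obtaining maps $\sigma$ and $\tau$. Taking $c$ to be a characteristic function shows that $\sigma(W)=U$ and $\tau(U)=W$. A map that carries an ultrafilter to itself is the identity on a member of that ultrafilter [CN, §9]. Thus $\sigma$ is injective on a set in $W$. After reindexing, we may assume that $U=W$ and that $\sigma$ is the identity.

By Łoś's theorem, for most $n$ the map $f_n:D_n\to\hat L_n$ is a field embedding, and $|f_n(c)|<1$ for all sufficiently small $c$. Multiplicativity makes such an embedding continuous, so it extends to $\hat K_n$.

The ultraproduct of these extensions is continuous and agrees with the extension of $F$ on a dense set, hence everywhere. Łoś's theorem now gives $f_n[K_n]=L_n$ for most $n$. The argument just used gives continuity of $f_n^{-1}$. This proves (2).

For (1), the fraction fields are separable. An isomorphism of the rings extends to the ultraproducts of the fraction fields. The extension is a homeomorphism, since the nonzero multiples of the valuation ring form a neighbourhood base at $0$. Apply (2) and Łoś's theorem.

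For (3), we may ignore $p=2$. As noted in [Sh405], the valuation ring is then $\{x:1+\pi x^2\text{ is a square}\}$, where $\pi$ is a uniformizer. Its image under a field isomorphism $F$ is $\{y:1+F(\pi)y^2\text{ is a square}\}$, which is a neighbourhood of $0$ by Hensel's lemma. So $F$ is open, and likewise $F^{-1}$. By (2), a field of characteristic zero would be isomorphic to one of positive characteristic. ∎

### 1.9 Context

We turn to Proposition B. Stronger conditions are smaller.

Let $\mathbb B$ be the set of boxes, ordered by inclusion. It adds a point $x\in X$. For a box $q$, define $i_j(q)$ recursively as the least $i>i_{j-1}(q)$ such that $\nu(i)=\nu(j)$ and $\{0,\dots,j+1\}\subseteq q_i$, starting from $i_{-1}(q)=-1$. Put $q'\le_nq$ if $q'\subseteq q$ and $i_j(q')=i_j(q)$ for all $j<n$. If $q^{n+1}\le_nq^n$ for all $n$, then the intersection of the $q^n$ is a box and is $\le_nq^n$ for each $n$.

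Suppose given $q$, $n$ and a name for a ground model object. Shrink $q_{i_j(q)}$ to $\{0,\dots,j+1\}$ for $j<n$. Run through the $(n+1)!$ assignments to these coordinates, each time shrinking the other coordinates so as to decide the name. This gives a $\le_n$-extension on which the value depends only on those $n$ coordinates of $x$.

Thus $\mathbb B$ satisfies Axiom A. By fusion, any countably many names for integers become continuous functions of $x$ below some extension of a given box. In particular:

**(D)** A name for a member of a finite ground model set can be confined to at most $(n+1)!$ values by a $\le_n$-extension.

Mathias forcing, with its usual Axiom A orderings, also satisfies (D). Apply pure decision successively to the $2^n$ subsets of the first $n$ elements of the infinite part.

Start with CH. Take the countable support iteration of length $\omega_2$ that uses $\mathbb B$ at even stages, including all limit stages, and Mathias forcing at odd stages. Write $V_\alpha$ for the intermediate models. We use the following standard facts; see [Ba, §§5, 7], [Sh-f, Ch. III] and [BS].

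**(I1)** Cardinals are preserved, CH holds in $V_\alpha$ for $\alpha<\omega_2$, and finally $2^{\aleph_0}=\aleph_2$. No real first appears at a stage of uncountable cofinality. Over $V_\alpha$, the remaining forcing is equivalent to a countable support iteration of the corresponding posets.

**(I2)** For finite $E$, write $p'\le_{E,n}p$ if $p'\le p$ and $p'{\restriction}\beta\Vdash p'(\beta)\le_np(\beta)$ for all $\beta\in E$. A name for a countable set of ordinals can be covered by a countable ground model set by passing to a $\le_{E,n}$-extension. If $p_{n+1}\le_{E_n,n}p_n$, where the $E_n$ increase and exhaust the union of the supports, then the $p_n$ have a common extension.

**(I3)** Given finitely many predicates on $H(\omega_1)$ in the final model, there are arbitrarily large $\delta<\omega_2$ of cofinality $\omega_1$ such that their restrictions to $V_\delta$ belong to $V_\delta$, and $H(\omega_1)^{V_\delta}$ with these restrictions is an elementary substructure.

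In the next three lemmas, $\mathbb S$ is any countable support iteration of $\mathbb B$ and Mathias forcing.

### 1.10 Lemma

*If $p\in\mathbb S$ and $\dot z$ names a member of a finite ground model set, then some $p'\le_{E,n}p$ confines $\dot z$ to at most $((n+1)!)^{|E|}$ values.*

*Proof.* Induct on $|E|$. If $E$ is empty, decide $\dot z$. Otherwise let $\beta=\max E$.

After forcing with $\mathbb S_{\beta+1}$, some extension of the rest of $p$ decides $\dot z$. Let $\dot z_1$ name the value decided. Covering the support of this extension by (I2), we obtain $p_1\le_{E,n}p$ forcing $\dot z=\dot z_1$.

By (D), replace $p_1(\beta)$ by a $\le_n$-extension that puts $\dot z_1$ in a set $\dot Z_1$ of size at most $(n+1)!$. Here $\dot Z_1$ is an $\mathbb S_\beta$-name for a member of a finite ground model set. Apply the induction hypothesis to $\dot Z_1$ and $E\cap\beta$, and take the union of the possible values. ∎

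### 1.11 Lemma

*Let $Z\subseteq2^\omega$ be closed, and let $p\in\mathbb S$ force $\dot\xi\in Z$. There are finite sets $Y_s\subseteq Z$, for $s\in\omega^{<\omega}$, such that for every $g\in\omega^\omega$ some extension of $p$ forces*
$$(\forall n)(\exists y\in Y_{g\restriction n})\quad\dot\xi{\restriction}g(n)=y{\restriction}g(n).$$

*Proof.* We construct conditions $p_s$, beginning with $p_\emptyset=p$, and enumerate the support of each as it is chosen. Given $s$ of length $n$, let $E_s$ consist of the first $n$ elements of the support of each $p_t$ with $t\subseteq s$. Put $c=((n+1)!)^{|E_s|}$.

For each $k$, Lemma 1.10 gives $p^k\le_{E_s,n}p_s$ and $\bar y^k\in Z^c$ such that $p^k$ forces $\dot\xi$ to agree below $k$ with an entry of $\bar y^k$. Let $\bar y$ be a cluster point of the $\bar y^k$, and let $Y_s$ be its set of entries.

Given $k$, choose $k'\ge k$ such that $\bar y^{k'}$ and $\bar y$ agree below $k$, and set $p_{s^\frown k}=p^{k'}$. For every $g$, the conditions $p_{g\restriction n}$ have a common extension by (I2). ∎

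### 1.12 Lemma

*Let $Z\subseteq2^\omega$ be closed, and let $p\in\mathbb B*\dot{\mathbb S}$ force $\dot\xi\in Z$. There are a box $q$ and continuous maps $\Phi_l:q\to Z$, for $l<\omega$, with the following property.*

*For every $a\in q$, thin set $T$, function $k\in\omega^\omega$ and ultrafilter $W$, all in the ground model, there are $Y\in W$ and an extension of $p$ forcing $\dot x{\restriction}T=a{\restriction}T$ and*
$$(\forall m\in Y)(\exists l\le m)\quad\dot\xi{\restriction}k(m)=\Phi_l(a){\restriction}k(m).$$

*Proof.* Apply 1.11 in the extension by $\mathbb B$, obtaining names $\dot Y_s$. By 1.9 there are a box $q$ below the first coordinate of $p$, integers $c_s$, and continuous maps $\Phi_{s,j}:q\to Z$ such that
$$q\Vdash\dot Y_s\subseteq\{\Phi_{s,j}(\dot x):j<c_s\}.$$
For a finite initial segment $t$ of a point of $q$, let $\Phi_{s,j,t}(a)$ be the value of $\Phi_{s,j}$ at the point obtained by overwriting $a$ with $t$. Enumerate all the $\Phi_{s,j,t}$ as $\Phi_0,\Phi_1,\dots$.

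Now fix $a,T,k,W$. We choose $m_0<m_1<\cdots$ and integers $k_n,i_n$. Put $i_{-2}=i_{-1}=-1$, and let $s_n$ list the $k_{n'}$ with $n'<n$ and $n'\equiv n\pmod2$. We require:

(i) every $\Phi_{s_n,j,t}$ with $|t|=i_{n-2}+1$ occurs among $\Phi_0,\dots,\Phi_{m_n}$;

(ii) $k_n\ge k(m)$ for all $m<m_{n+1}$;

(iii) $i_n>i_{n-2}$, $\ i_n\notin T$, $\ \nu(i_n)=\nu(\lfloor n/2\rfloor)$, and $\{0,\dots,n\}\subseteq q_{i_n}$;

(iv) $\Phi_{s_n,j}(z){\restriction}k_n$ depends only on $z{\restriction}i_n$, for each $j<c_{s_n}$.

These choices can be made in the order $m_0,m_1,k_0,i_0,m_2,k_1,i_1,m_3,\dots$. Clause (iv) holds for all large $i_n$ by uniform continuity.

Choose $e\in\{0,1\}$ such that
$$Y=\bigcup_{n\equiv e\ (2)}[m_n,m_{n+1})\in W.$$
Let $q'$ agree with $q$ at the coordinates $i_n$ with $n\equiv e$, and let $q'_i=\{a_i\}$ elsewhere. By (iii), $q'$ is a box forcing $\dot x{\restriction}T=a{\restriction}T$. On the second coordinate, take a name for the condition given by 1.11 for $g=\langle k_e,k_{e+2},\dots\rangle$.

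Below this condition, let $n\equiv e$. For some $j$ we have $\xi{\restriction}k_n=\Phi_{s_n,j}(x){\restriction}k_n$. The points $x$ and $a$ agree strictly between $i_{n-2}$ and $i_n$. By (iv),
$$\xi{\restriction}k_n=\Phi_{s_n,j,t}(a){\restriction}k_n,\qquad t=x{\restriction}(i_{n-2}+1).$$
Clauses (i) and (ii) give the conclusion for all $m\in[m_n,m_{n+1})$. ∎

### 1.13 Proof of Proposition B

Work in the final model, and fix countable dense sets $Q_m\subseteq L_m$. Suppose we are given points $h(a,\varepsilon)\in\prod Q_m$ and thin sets $T(\varepsilon)$ such that
$$d\big(h(a,\varepsilon),h(a',\eta)\big)\le_W3\varepsilon\tag{$\dagger$}$$
whenever $a{\restriction}T(\varepsilon)=a'{\restriction}T(\varepsilon)$ and $\eta$ is eventually below $\varepsilon$. We shall find a box $q$ and finite sets $\mathcal F_m$ of continuous functions such that, for each $a\in q$, the net $h(a,\varepsilon)$ converges to a point of
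$$\prod_m\{\Phi(a):\Phi\in\mathcal F_m\}/W.$$

This proves both assertions. For B(2), take $h(a,\varepsilon)$ within $\varepsilon$ of $H(a)$. For B(1), given a Cauchy filter, take $h(a,\varepsilon)$ independent of $a$, with its $\varepsilon$-ball in the filter.

Identify with $\omega$ the set of triples $(m,e,r)$, where $e\in Q_m$ and $r$ is a positive rational. Let $Z\subseteq2^\omega$ consist of the sets $\xi$ of triples such that
$$(m,e,r),(m,e',r')\in\xi\ \Longrightarrow\ d(e,e')\le r+r'.$$
This set is closed.

Choose $\delta$ as in (I3) for $W,h,T$, with the sequence of metric spaces $Q_m$ in $V_\delta$. Work in $V_\delta$, and let $W_0,h_0,T_0$ be the restrictions. Some condition $p$ in the remaining forcing forces that names $\dot W,\dot h,\dot T$ extend these objects, that $\dot W$ is an ultrafilter, and that $(\dagger)$ holds.

The remaining forcing starts with $\mathbb B$, adding $\dot x$. It then adds a dominating real. So there is a name $\dot\eta$ for a member of $\mathcal E$ eventually below every member of $\mathcal E\cap V_\delta$. Apply 1.12 to
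$$\dot\xi=\{(m,e,r):d(\dot h(\dot x,\dot\eta)(m),e)\le r\},$$
obtaining $q$ and the maps $\Phi_l$.

Given $a\in q$ and $\varepsilon$ in $V_\delta$, put $u_m=(m,h_0(a,\varepsilon)(m),3\varepsilon(m))$. Use 1.12 with $a$, $T_0(\varepsilon)$, $W_0$ and $k(m)=u_m+1$. By $(\dagger)$, the resulting condition forces $u_m\in\dot\xi$ for $\dot W$-most $m$. It therefore forces the set
$$\{m:(\exists l\le m)\ u_m\in\Phi_l(a)\}$$
into $\dot W$. This set belongs to $V_\delta$, so it is in $W_0$.

By elementarity, the following holds in the final model for **all** $a\in q$ and $\varepsilon\in\mathcal E$:
$$\text{for $W$-most }m,\quad(\exists l\le m)\ \ \big(m,h(a,\varepsilon)(m),3\varepsilon(m)\big)\in\Phi_l(a).\tag4$$

If $\Phi_l(a)$ contains triples $(m,e,r)$ with the given $m$ and arbitrarily small $r$, completeness of $L_m$ gives a unique point within $r$ of $e$ for all its triples $(m,e,r)$. Call this point $\Psi_{m,l}(a)$. Otherwise let $\Psi_{m,l}(a)$ be a fixed point of $L_m$. The functions $\Psi_{m,l}$ are Borel.

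Fix $a$. If each $\varepsilon(m)$ is small enough, no $l\le m$ of the second kind can witness (4). Then $h(a,\varepsilon)$ is within $3\varepsilon$ of a point $z_\varepsilon$ of
$$\prod_m\{\Psi_{m,l}(a):l\le m\}/W.$$
For $\eta\le\varepsilon$ we have $d(z_\varepsilon,z_\eta)\le_W9\varepsilon$. The displayed set is uniformly discrete, so $z_\varepsilon$ is eventually constant. Its eventual value is the limit of the net.

Finally, the restrictions of all the $\Psi_{m,l}$ to some comeager subset of $q$ are continuous. By 1.4(b), that subset contains a box. Restrict to this box and put $\mathcal F_m=\{\Psi_{m,l}:l\le m\}$. ∎

### 1.14 Corollary

*In this model the following hold for all ultrafilters $U,W$ on $\omega$.*

1. *The field $\mathbb R^\omega/U$ is Scott complete: every Dedekind cut whose two sides come arbitrarily close is determined by an element.*
2. *For subfields $K,L\subseteq\mathbb R$, the ordered fields $K^\omega/U$ and $L^\omega/W$ are isomorphic if and only if $K=L$ and $U\cong W$.*
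3. *The field $\mathbb R^\omega/U$ and the semiring $\mathbb N^\omega/U$ have no nontrivial automorphisms.*

*Proof.* A cut as in (1) determines a Cauchy filter, so B(1) applies. For (2), apply A(2), noting that the only continuous embedding of $K$ in $\mathbb R$ is the inclusion. If also $U=W$, then $\sigma$ is the identity on a set in $U$, so $K^\omega/U$ is rigid as an ordered field. This gives (3): automorphisms of $\mathbb R^\omega/U$ preserve order, and those of $\mathbb N^\omega/U$ extend to order automorphisms of $\mathbb Q^\omega/U$. ∎

The consistency of (1) for one ultrafilter, which answered a question in [KeSc], is proved in [Sh405].

### 1.15 Remark

In ZFC there is a discrete valuation ring with residue field of size $\aleph_1$ for which A(1) fails at every ultrafilter.

Let $R_\alpha=\mathbb Q(x_\xi:\xi<\alpha)[t]_{(t)}$ and $R=R_{\omega_1}$. Choose injections $e_\alpha:\alpha\to\omega$, for $\alpha<\omega_1$, any two of which agree almost everywhere on their common domain [Ku, II §5]. Let $f^\alpha_n$ be the automorphism of $R_\alpha$ that fixes $t$ and sends
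$$x_\xi\mapsto x_\xi+\max(n,e_\alpha(\xi)).$$
For $\alpha<\beta$, the map $f_n^\beta$ extends $f_n^\alpha$ for all large $n$. Since $R^\omega/U=\bigcup_\alpha R_\alpha^\omega/U$, the ultraproducts of these maps combine into an automorphism.

Suppose this automorphism is an ultraproduct of maps $f_n$. By Łoś's theorem, some $f_n$ extends $f_n^\alpha$ for uncountably many $\alpha$. Then $\xi\mapsto f_n(x_\xi)-x_\xi$ is a finite-to-one map from $\omega_1$ to $\omega$, which is impossible.

## 2. The isomorphism without the continuum hypothesis

### 2.1 Context

Now let $V_\alpha$, for $\alpha\le\omega_2$, be the stages of the countable support iteration of Miller forcing over CH. Conditions are superperfect trees in which every splitting node has infinitely many immediate successors. Fact (I1) applies. We also use the following results.

**(M1)** The Laver property holds [BJ, §§6.3, 7.3]. Suppose $y\in\omega^\omega$ in a later model is bounded by a function in $V_\alpha$, and $h\in V_\alpha$ is positive and tends to infinity. Then there is $S\in V_\alpha$ with $y(k)\in S(k)$ and $|S(k)|\le h(k)$ for all $k$.

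**(M2)** A P-point in $V_\alpha$ generates a P-point in each later model. In the final model, any two ultrafilters have the same image under some finite-to-one map [BS].

Fix an ultrafilter $U$ on the primes. By (M2), its image $\mathcal D$ under some finite-to-one map is generated by a P-point of an intermediate model containing that map. Rename that model $V_0$, and let $I_k$ be the fibres of the map.

In this section, "most $k$" refers to $\mathcal D$. "Almost all $p$" means all $p\in I_k$, for most $k$. The latter notion defines a filter $U_0\subseteq U$.

### 2.2 Definition

A function $j\in\omega^\omega$ is *$\alpha$-slow* if it is pointwise bounded by some $j^*\in V_{\alpha+1}$ with the following property: whenever $h\in V_\alpha$ tends to infinity, $j^*(k)\le h(k)$ for most $k$.

Constants are $\alpha$-slow. So is the function obtained by coding two $\alpha$-slow functions with a fixed pairing function.

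### 2.3 Lemma

*Let $\alpha<\beta$, let $(Z_k)$ be a sequence of closed subsets of $2^\omega$ coded in $V_\alpha$, and let $y\in\prod Z_k$ belong to $V_\beta$. There are a sequence $(z_l)\in V_\alpha$ of points of $\prod Z_k$ and an $\alpha$-slow $j\in V_\beta$ such that, for every $g\in\omega^\omega\cap V_\alpha$,*
$$y(k){\restriction}g(k)=z_{j(k)}(k){\restriction}g(k)\quad\text{for most }k.$$

*Proof.* We begin with a single point $z\in V_{\alpha+1}$ of a closed set $Z\subseteq2^\omega$ coded in $V_\alpha$. We claim that there are a sequence $(z_l)\in V_\alpha$ in $Z$ and an $\alpha$-slow $j\in V_{\alpha+1}$ such that, for every $g\in V_\alpha$,
$$z{\restriction}g(k)=z_{j(k)}{\restriction}g(k)\quad\text{for most }k.\tag5$$

Below any condition there is a tree $T$ with points $z_s\in Z$ attached to its splitting nodes, such that the part of $T$ through the $i$-th successor of $s$ forces $\dot z{\restriction}i=z_s{\restriction}i$. To obtain it, decide longer and longer segments of $\dot z$ above the successors of a splitting node, and pass to a convergent subsequence. Repeat at the next splitting nodes, and fuse. Number the splitting nodes of $T$ by $s\mapsto\#s$, and write $z_{\#s}=z_s$.

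Let $g,h\in V_\alpha$, with $h$ tending to infinity, and let $S\le T$. Suppose $s,t$ are consecutive splitting nodes of $S$, and $t$ extends the $i$-th successor of $s$ in $T$. Put
$$J(t)=\{k:i<g(k)\text{ and }h(k)<\#t\}.$$
This set is finite. For fixed $s$, each $k$ lies in only finitely many of these sets.

We can therefore build two superperfect subtrees of $S$ with the same stem as $S$, adding next splitting nodes one at a time, so that all the sets $J(t)$ used are pairwise disjoint. For one of the two subtrees, the union $J$ of its sets is not in $\mathcal D$.

Consider a generic branch through that subtree and a large $k\notin J$. Let $t$ be the first splitting node on the branch with $\#t>h(k)$, and let $s$ be the preceding one. Then $\#s\le h(k)$. Since $k\notin J(t)$, the points $z$ and $z_s$ agree below $g(k)$. By density, $T$ forces that for all such $g,h$,
$$(\exists l\le h(k))\quad z{\restriction}g(k)=z_l{\restriction}g(k)\qquad\text{for most }k.$$

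Let $j(k)$ be the least $l\le k$ for which $z_l$ is closest to $z$. Apply the last display with $h(k)\le k$, and with $g(k)$ large enough to separate the distinct points among $z_0,\dots,z_k$. This gives both (5) and $j(k)\le h(k)$ for most $k$. The claim follows.

Apply the claim first to a real $z\notin V_\alpha$. Let $g^*(k)$ be the length of agreement of $z$ and $z_{j(k)}$. Then $g^*$ dominates every function of $V_\alpha$ modulo $\mathcal D$, so $j$ is not constant on any set in $\mathcal D$. Since $\mathcal D$ is a P-point, modifying $j+1$ off a set in $\mathcal D$ gives a positive $\alpha$-slow function $h^*\in V_{\alpha+1}$ tending to infinity.

Now consider $y$. By (M1) over $V_{\alpha+1}$, there are an array $z=(z(k,i))\in\prod_kZ_k^\omega$ in $V_{\alpha+1}$ and indices $i(k)<h^*(k)$ such that
$$y(k){\restriction}g^*(k)=z(k,i(k)){\restriction}g^*(k).$$
Apply the claim to this array, regarded as one point of a compact subset of $2^\omega$. We obtain arrays $z_l$ and an $\alpha$-slow $j$. For every $g\in V_\alpha$ and most $k$, the entries $z(k,i)$ and $z_{j(k)}(k,i)$ agree below $g(k)$ for all $i\le k$. Also $i(k)\le k$ for most $k$.

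The points $(z_l(k,i))_k$, indexed by the pairs $(l,i)$, and the index function $k\mapsto(j(k),i(k))$ are as required. ∎

### 2.4 Matched rings

Put $A=\prod\mathbb Q_p$ and $B=\prod\mathbb F_p((t))$. For a nonzero element $x$ of either field at $p$, let $\operatorname{rv}(x)\in\mathbb Z\times\mathbb F_p^\times$ consist of its valuation $v(x)$ and its leading coefficient. Put $\operatorname{rv}(0)=0$.

A subset of $A\times B$ is *matched* if every $(a,b)$ in the subring it generates satisfies $\operatorname{rv}a(p)=\operatorname{rv}b(p)$ for almost all $p$. A directed union of matched sets is matched. A matched ring is *full* if it projects onto $A$ and onto $B$. A full matched ring induces the isomorphism required in (AK).

**Lemma.** *If $\Theta$ is countable and matched, and $a\in A$, then $\Theta\cup\{(a,b)\}$ is matched for some $b\in B$. The same holds with the sides reversed.*

*Proof.* Pas [Pa] proved that field quantifiers can be eliminated in henselian valued fields of residue characteristic zero with an angular component map. By compactness this has the following consequence. Given finitely many $P_i\in\mathbb Z[\bar x,z]$, there are finitely many $Q_j\in\mathbb Z[\bar x]$ such that, for all large $p$, tuples $\bar a$ from $\mathbb Q_p$ and $\bar b$ from $\mathbb F_p((t))$ with the same values $\operatorname{rv}Q_j$ give the same set of possible tuples $(\operatorname{rv}P_i)_i$ as $z$ varies.

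Thus each finite set of requirements on $b(p)$ can be met for almost all $p$. List the countably many requirements. Choose $b(p)$ to meet the longest possible initial segment of the list of length at most $p$. ∎

### 2.5 Lemma

Suppose $\Gamma\in V_\alpha$ is a full matched ring in the sense of $V_\alpha$. For $\beta>\alpha$, let $\Gamma^\beta$ consist of the $u\in(A\times B)^{V_\beta}$ for which there are a sequence $(u_l)\in V_\alpha$ from $\Gamma$ and an $\alpha$-slow $j\in V_\beta$ with
$$u{\restriction}I_k=u_{j(k)}{\restriction}I_k\quad\text{for most }k.$$

(a) *$\Gamma^\beta$ is a matched ring containing $\Gamma$.*

(b) *If $(a,b)\in\Gamma^\beta$, there is $g\in V_\alpha$ such that, for almost all $p$, either $a(p)=0$ or $|v(a(p))|\le g(p)$.*

(c) *For each $x\in\prod\mathbb Z_p$ in $V_\beta$, there is $(c,c')\in\Gamma^\beta$ such that, for every $g\in V_\alpha$, we have $v(x(p)-c(p))\ge g(p)$ for almost all $p$.* We call this pair an *$\alpha$-approximation* to $x$.

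(d) *If $\alpha<\gamma<\beta$ and $\Lambda\supseteq\Gamma^\gamma$ is a full matched ring of $V_\gamma$, then $\Gamma^\beta\subseteq\Lambda^\beta$.*

*Clauses (b) and (c) also hold with the sides reversed.*

*Proof.* (a) Closure under the ring operations follows by pairing indices. Let $Y_l\in\mathcal D$ be the set of $k$ such that the two components of $u_l$ have the same rv throughout $I_k$. The P-point property in $V_\alpha$ gives $h\in V_\alpha$ tending to infinity such that most $k$ belong to $\bigcap_{l\le h(k)}Y_l$. Since $j$ is $\alpha$-slow, $u$ is matched.

(b) For most $k$ we have $j(k)\le k$. For $p\in I_k$, take a bound for the finitely many relevant values arising from $u_0(p),\dots,u_k(p)$.

(c) Apply 2.3 to the spaces $\prod_{p\in I_k}\mathbb Z_p$, and use fullness of $\Gamma$.

(d) Let $u\in\Gamma^\beta$ be given by $(u_l)$ and $j$, where $j\le j^*$ as in 2.2. Apply 2.3 over $V_\gamma$ to the finite spaces $\{0,\dots,j^*(k)\}$. This gives a sequence $(j_l)\in V_\gamma$ of functions bounded by $j^*$, and a $\gamma$-slow $i$, such that $j(k)=j_{i(k)}(k)$ for most $k$.

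Each $j_l$ is $\alpha$-slow, so together with the original sequence it defines an element of $\Gamma^\gamma\subseteq\Lambda$. These elements and $i$ witness $u\in\Lambda^\beta$. ∎

### 2.6 Amalgamation

For $x,y\in A$, let $[x:y](p)=x(p)/y(p)$ when this quotient is defined and lies in $\mathbb Z_p$. Let it be $0$ otherwise.

**Lemma.** *Work in $V_\beta$, with $\Gamma$ as in 2.5. Let $\Theta$ be a matched ring containing an $\alpha$-approximation to $[x:y]$ for all $x,y$ in its first projection. Then $\Theta\cup\Gamma^\beta$ is matched.*

*Proof.* It suffices to compare rv modulo an arbitrary ultrafilter extending $U_0$. Modulo this ultrafilter, $\Gamma^\beta$ and $\Theta$ induce rv-preserving field embeddings $\gamma$ and $\theta$. Their domains are the fields $C$ and $E$ generated by the respective first projections. The embeddings agree on the field $C_0$ generated by the first projection of $\Theta\cap\Gamma^\beta$.

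Let $w$ be the coarsening of $v$ by the convex subgroup generated by the integer-valued functions in $V_\alpha$. By 2.5(b), $w$ is trivial on $C$.

Suppose $x,y\in E^\times$ and $w(x)=w(y)$. One of $x/y$ and $y/x$ is $v$-integral. The hypothesis on approximations therefore gives $c\in C_0$ with $w(x-cy)>w(x)$.

It follows that every finite-dimensional $C_0$-subspace of $E$ has a basis with distinct $w$-values. Indeed, elements with distinct values are linearly independent, so only finitely many values occur. Choose one element of each value. By the preceding paragraph and descending induction on the value, these elements span.

Using such a basis $e_1,\dots,e_r$, the class of any given element of the ring generated by $\Theta\cup\Gamma^\beta$ can be written as
$$\Big(\sum_jc_je_j,\ \sum_j\gamma(c_j)\theta(e_j)\Big),\qquad c_j\in C.$$
Corresponding terms have the same rv. The nonzero terms on the left have distinct $w$-values, and hence distinct $v$-values. On each side, the rv of the sum is therefore that of the term of least value, and these agree. ∎

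### 2.7 Construction

We choose full matched rings $\Gamma_\beta\in V_\beta$, for $\beta<\omega_2$, such that
$$\Gamma_\alpha^\beta\subseteq\Gamma_\beta\qquad(\alpha<\beta).$$
The recursion is carried out on names, so the sequence constructed before stage $\beta$ belongs to $V_\beta$. At stage $0$, use CH and 2.4 in a back-and-forth argument.

Let $\beta>0$. By 2.5(a,d),
$$\Lambda=\bigcup_{\alpha<\beta}\Gamma_\alpha^\beta$$
is an increasing union of matched rings. If $\beta$ has uncountable cofinality, every real of $V_\beta$ appears earlier. Then $\Lambda$ is full, and we take $\Gamma_\beta=\Lambda$.

Otherwise choose a nondecreasing sequence $(\alpha_n)$ cofinal in $\beta$, constant if $\beta$ is a successor. Work in $V_\beta$. Suppose $\Theta$ is countable, $\Theta\cup\Lambda$ is matched, and $a\in A$. We show that $a$ can be added to the first projection while keeping these properties.

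By 2.5(c), closing off in $\omega$ steps gives a countable $\Lambda_0\subseteq\Lambda$ with the following property. For every $n$, and all $x,y$ in the ring generated by $a$ and the first projection of $\Theta\cup\Lambda_0$, the set $\Lambda_0$ contains an $\alpha_n$-approximation to $[x:y]$ from $\Gamma_{\alpha_n}^\beta$.

By 2.4, choose $b$ such that $\Theta\cup\Lambda_0\cup\{(a,b)\}$ generates a matched ring $\Theta'$. By 2.6, $\Theta'\cup\Gamma_{\alpha_n}^\beta$ is matched for every $n$. Hence $\Theta'\cup\Lambda$ is matched.

The same argument adds any element of $B$ to the second projection. Since CH holds in $V_\beta$, a back-and-forth construction of length $\omega_1$, with unions at limits, gives a full matched ring $\Gamma_\beta\supseteq\Lambda$.

Finally, $\bigcup_{\beta<\omega_2}\Gamma_\beta$ is a full matched ring in the Miller model. It induces an isomorphism of valued fields
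$$\prod_p\mathbb Q_p/U\;\cong\;\prod_p\mathbb F_p((t))/U$$
that is the identity on the value group and on the residue field. This proves Proposition C. ∎
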